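\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hfhat}{\widehat{\mathit{HF}}}
\newcommand{\hfkhat}{\widehat{\mathit{HFK}}}
\newcommand{\Lint}{\mathcal{L}^{\circ}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\im}{\operatorname{Im}}

\title{L-spaces and cyclic branched covers of toroidal links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $n$-fold cyclic branched cover of a prime toroidal link in a homology 3-sphere is not a Heegaard Floer $L$-space for any $n\geq 2$. This settles the Floer-theoretic part of a conjecture of Boyer--Gordon--Hu, who proved it for satellite links and for $n$ of the form $2^k$ or $3\cdot 2^k$. The proof rests on an inequality which bounds the genera of the two sides of an essential torus in an $L$-space in terms of the intersection number of their longitudes.
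\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Cyclic branched covers are among the main testing grounds for the $L$-space conjecture \cite{bgw,juhasz}. This conjecture predicts that an irreducible rational homology 3-sphere fails to be an $L$-space exactly when it has a coorientable taut foliation, and exactly when its fundamental group is left-orderable. Gordon and Lidman conjectured that every cyclic branched cover of a prime satellite knot has the last two properties \cite{gl}, and Boyer, Gordon, and Hu extended their conjecture to all prime, oriented, toroidal links in $S^3$ \cite[\S2.2]{bgh}. Since $L$-spaces have no coorientable taut foliations \cite{os-genus}, it predicts in particular that none of these covers is an $L$-space. Boyer, Gordon, and Hu confirmed this prediction when some essential torus has the whole link on one side, and for arbitrary prime toroidal links when the degree of the cover is $2^k$ or $3\cdot 2^k$. To our knowledge, the other degrees, beginning with five, have remained open.

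In this article, we prove the prediction in every degree. We do so by studying arbitrary gluings along a torus, which include the splices considered by Baldwin and Sivek \cite{bs}.

Recall that an \emph{$L$-space} is a rational homology 3-sphere $Y$ with
\[\dim \hfhat(Y;\Z/2\Z)=|H_1(Y;\Z)|.\]
Let $L$ be an oriented link in an integer homology 3-sphere. We write $\Sigma_n(L)$ for the $n$-fold cyclic branched cover determined by sending each meridian of $L$ to $1\in\Z/n\Z$. We call $L$ \emph{prime} if its exterior is irreducible and every sphere meeting $L$ transversely in two points bounds a ball which meets $L$ in an unknotted arc. We call $L$ \emph{toroidal} if its exterior contains an essential torus, meaning one which is incompressible and not boundary-parallel. Here is our main result.

\begin{theorem}\label{thm:main}
Let $L$ be a prime, oriented, toroidal link in an integer homology 3-sphere. Then $\Sigma_n(L)$ is not an $L$-space for any $n\geq 2$.
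\end{theorem}

In the new cases there are components of $L$ on both sides of the torus, as when one applies a satellite operation to each component of a Hopf link. If $\Sigma_n(L)$ is a rational homology sphere, then the torus lifts to a single torus, which divides $\Sigma_n(L)$ into two \emph{knot manifolds}. These are compact, connected, oriented, irreducible 3-manifolds bounded by an incompressible torus. A \emph{rational Seifert surface} for a knot manifold $M$ with $b_1(M)=1$ is a connected, oriented surface which generates $H_2(M,\partial M)$, and whose boundary consists of coherently oriented essential curves. We deduce Theorem \ref{thm:main} from the following constraint on all toroidal $L$-spaces.

\begin{theorem}\label{thm:inequality}
Suppose that $Y=M_1\cup M_2$ is an $L$-space obtained by gluing two knot manifolds along their boundaries. Let $F_i\subset M_i$ be rational Seifert surfaces of minimal genus, and let $N=|\partial F_1\cdot\partial F_2|$. Then
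\[N(N-4)\geq 4\,g(F_1)\,g(F_2).\]
\end{theorem}

The number $N$ divides $|H_1(Y)|$, but it can be far smaller. For the branched covers above it is equal to $n$.

Splices are the gluings with $N=1$. That they are not $L$-spaces was proved by Hedden and Levine for nontrivial knots in homology sphere $L$-spaces \cite{hl}, and more generally by Eftekhary \cite{eftekhary} and by Hanselman, Rasmussen, and Watson \cite{hrw}. The last authors showed that toroidal $L$-spaces have $|H_1|\geq 5$, with equality for certain gluings of trefoil exteriors. Those examples have $N=5$, the least value that Theorem \ref{thm:inequality} allows when both genera are positive. The closest precedent is the slope detection theorem of \cite{bgh}. It constrains the $L$-space fillings of a knot manifold in terms of its genus when the first homology is $\Z$, and gives a constraint independent of the genus when the longitude is only assumed to be nullhomologous. The pieces of a branched cover usually have a great deal of torsion in their homology, so the point of Theorem \ref{thm:inequality} is that it retains the genus with no homological hypotheses.

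Baldwin and Sivek proved the instanton version of the splicing theorem by locating the obstruction in the extremal summands associated with minimal genus Seifert surfaces for the two sides \cite{bs}. These summands are nonzero for the gluing which matches the longitudes, and they persist when the gluing is changed by a Dehn twist to produce the splice. Analogous summands appear in our proof, where an extremal generator on either side rules out an arithmetic progression of slopes, whose spacing is at most inversely proportional to the genus. We keep track of this generator using work of Rasmussen and Rasmussen \cite{rr}, and we combine the two sides using the gluing theorem of \cite{hrw}.

Theorem \ref{thm:main} combines with the study of Seifert links in \cite{bgh-seifert} to identify the non-hyperbolic prime links which can have an $L$-space branched cover. Recall that the \emph{ADE links} are the boundaries of the plumbings of positive Hopf bands along the simply laced Dynkin diagrams.

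\begin{corollary}\label{cor:ade}
Let $L\subset S^3$ be a nontrivial, prime, oriented link such that $\Sigma_n(L)$ is an $L$-space for some $n\geq 2$. Then either $L$ is hyperbolic, or it is an ADE link up to mirroring and reorienting its components.
\end{corollary}

We do not construct foliations or left-orders, so we do not settle the other parts of the conjecture of Boyer, Gordon, and Hu in general. They follow whenever the $L$-space conjecture is known for the covers in question, as in the next corollary.

\begin{corollary}\label{cor:graph}
Let $L\subset S^3$ be a prime, oriented, toroidal link whose exterior is a graph manifold. Then $\Sigma_n(L)$ has a coorientable taut foliation and a left-orderable fundamental group for every $n\geq 2$.
\end{corollary}

It is natural to ask for the same conclusions in the setting of Theorem \ref{thm:inequality}.

\begin{question}
If a rational homology sphere $M_1\cup M_2$ violates the inequality of Theorem \ref{thm:inequality}, must it have a coorientable taut foliation and a left-orderable fundamental group?
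\end{question}

The results that we quote are collected in \S\ref{sec:background}, and the two theorems and their corollaries are proved in \S\ref{sec:proof}. The main input is Theorem \ref{thm:progression}, a statement about a single knot manifold, to which \S\ref{sec:extremal} is devoted.

\section{Background}\label{sec:background}

All Floer homology in this paper has coefficients in $\Z/2\Z$, and all knot manifolds are assumed from now on to have $b_1=1$. This is automatic for the two sides of a torus in a rational homology sphere.

Let $M$ be a knot manifold, let $H=H_1(M;\Z)$, and let $\iota:H_1(\partial M)\to H$ be induced by inclusion. The boundary of a rational Seifert surface represents a generator
\[u=d\lambda\]
of $\ker\iota$. Here $\lambda$ is a primitive class, called the \emph{longitude}, and $d\geq 1$ is the number of boundary components. We write $g(M)$ for the least genus of such a surface. A surface of this genus minimizes the Thurston norm and is not a disk, so the norm of a generator of $H_2(M,\partial M)$ is
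\begin{equation}\label{eqn:norm}
x(M)=2g(M)-2+d.
\end{equation}
Intersection with the surface defines a surjection $\phi:H\to\Z$ with kernel $\Tors H$, whose sign we fix so that $\phi(\iota\alpha)=\alpha\cdot u$. The subgroup $\im\iota\cong\Z\oplus\Z/d\Z$ is mapped by $\phi$ onto $d\Z$, with fibers of size $d$. The quotient
\[Q=H/\im\iota\cong H_1(M,\partial M)\cong H^2(M)\]
has the same order as $\Tors H$.

A \emph{slope} is a rational point of the circle $\mathbb{P}(H_1(\partial M;\R))$. For a slope $\alpha$, let $K_\alpha$ be the core of the solid torus in the Dehn filling $M(\alpha)$. Let $\Lint(M)$ be the interior, in the space of slopes, of the set of $\alpha$ for which $M(\alpha)$ is an $L$-space. The next theorem is due to Rasmussen and Rasmussen \cite[Theorem 1.6 and Corollary 3.6]{rr}; see also \cite[\S7]{hrw}.

\begin{theorem}\label{thm:interval}
The set $\Lint(M)$ consists of the slopes in an open arc, possibly empty, which does not contain $\lambda$. If $\alpha\in\Lint(M)$, then $\dim\hfkhat(M(\alpha),K_\alpha)=|H_1(M(\alpha))|$.
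\end{theorem}

These arcs govern which gluings are $L$-spaces.

\begin{theorem}[{\cite[Theorem 13]{hrw}}]\label{thm:gluing}
A union $M_1\cup_T M_2$ of knot manifolds is an $L$-space if and only if every slope on $T$ belongs to $\Lint(M_1)$ or to $\Lint(M_2)$.
\end{theorem}

Let $\Lambda$ be the ring of formal sums $\sum_{h\in H}a_h[h]$ with integer coefficients which vanish for $\phi(h)\ll 0$. Note that $1-[h]$ is invertible in $\Lambda$ when $\phi(h)\neq 0$. We write $\doteq$ for equality up to multiplication by some $\pm[h]$. The \emph{Turaev torsion} $\tau(M)\in\Lambda$ is well-defined up to this equivalence, and can be computed as follows \cite[Chapter II]{turaev}. The manifold $M$ is simple homotopy equivalent to a 2-complex with one vertex and with one more edge than it has faces. Let $e_j\in H$ be the class of the $j$th edge. The boundary map from faces to edges in the universal abelian cover is a matrix over $\Z[H]$, and we let $A_j$ be the square matrix obtained from it by deleting the $j$th edge. Then for every $j$,
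\begin{equation}\label{eqn:fox}
(1-[e_j])\,\tau(M)\doteq\det A_j.
\end{equation}

The group $\hfkhat(M(\alpha),K_\alpha)$ splits into summands indexed by relative $\mathrm{Spin}^c$ structures. We identify these with the elements of $H$, up to an overall translation, so that the $\mathrm{Spin}^c$ structures on $M(\alpha)$ correspond to the cosets of $\langle\iota\alpha\rangle$. The following are the standard Euler characteristic, symmetry, and norm detection properties of this splitting; see \cite[\S2]{rr}, \cite{ni}, and \cite{fjr}.

\begin{proposition}\label{prop:hfk}
Let $\alpha\in H_1(\partial M)$ be a primitive class with $a=\alpha\cdot u>0$.
\begin{enumerate}
\item The graded Euler characteristic of $\hfkhat(M(\alpha),K_\alpha)$ is $\doteq(1-[\iota\alpha])\,\tau(M)$. For a suitable overall sign, its coefficients sum to $1$ over each coset of $\langle\iota\alpha\rangle$.
\item In the grading by $\phi$, the highest and lowest nonzero summands are at distance $x(M)+a$, and the dimensions of the summands are symmetric about the midpoint.
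\end{enumerate}
\end{proposition}

We call the lowest of these summands \emph{extremal}. It is the sutured Floer homology of the complement of a minimal genus rational Seifert surface, and so it is the analogue of the top instanton knot homology groups which appear in \cite{bs}.

We next turn to branched covers. Let $L$ be a prime link in an integer homology sphere $W$, and view $W$ as an orbifold with cone angle $2\pi/n$ along $L$. The equivariant sphere and loop theorems (see \cite[Chapter 3]{bmp}) have two consequences. First, $\Sigma_n(L)$ is irreducible. Second, a torus $T\subset W-L$ has incompressible preimage in $\Sigma_n(L)$ provided that every compressing disk for $T$ in $W$, transverse to $L$, meets $L$ at least twice. We will also use the satellite case of Theorem \ref{thm:main}.

\begin{theorem}[{\cite[\S2.2]{bgh}}]\label{thm:satellite}
Let $L$ be a prime link in an integer homology 3-sphere. If the exterior of $L$ contains a knot manifold whose boundary is essential in that exterior, then $\Sigma_n(L)$ is not an $L$-space for any $n\geq 2$.
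\end{theorem}

Finally, we need a result of Tollefson and Wang on least weight taut normal surfaces. These are the normal surfaces which meet the 1-skeleton in the fewest points among the taut (in particular, norm-minimizing) representatives of their homology class.

\begin{theorem}[{\cite[\S3]{tw}}]\label{thm:normal}
Fix a triangulation of a compact, oriented, irreducible 3-manifold $M$ with incompressible boundary. Every nonzero $c\in H_2(M,\partial M)$ has a least weight taut normal representative. Any $n$ such representatives are compatible, and their Haken sum, suitably oriented, is a norm-minimizing representative of $nc$.
\end{theorem}

\section{The proofs}\label{sec:proof}

We begin by stating what an extremal summand tells us about one knot manifold. The proof is postponed to \S\ref{sec:extremal}.

\begin{theorem}\label{thm:progression}
Let $M$ be a knot manifold with $g(M)>0$. Then there is a class $\beta\in H_1(\partial M)$ with
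\[\beta\cdot u\geq g(M)\]
such that none of the classes $\beta+ju$, for $j\in\Z$, has slope in $\Lint(M)$.
\end{theorem}

To prove Theorem \ref{thm:inequality}, we will trap each arc $\Lint(M_i)$ between two consecutive terms of this progression. When the genera are large compared to $N$, the two arcs are then too short to cover the circle of slopes.

Let $Y=M_1\cup_T M_2$ be an $L$-space as in that theorem. Write $g_i=g(M_i)$, and let $u_i=d_i\lambda_i\in H_1(T)$ be the class of $\partial F_i$. Since $\lambda_i\notin\Lint(M_i)$, Theorem \ref{thm:gluing} gives
\begin{equation}\label{eqn:longitudes}
\lambda_2\in\Lint(M_1)\quad\text{and}\quad\lambda_1\in\Lint(M_2).
\end{equation}
In particular the longitudes are distinct slopes, and we can orient $T$ so that $u_1\cdot u_2=N>0$. We parametrize slopes by
\[r(v)=\frac{v\cdot u_2}{u_1\cdot v},\]
so that $r(\lambda_1)=\infty$ and $r(\lambda_2)=0$.

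\begin{lemma}\label{lem:trap}
If $g_1>0$, then there is a class $\beta_1\in H_1(T)$ such that the integers $k_1=u_1\cdot\beta_1$ and $p_1=\beta_1\cdot u_2$ satisfy $k_1\geq g_1$ and $0<p_1<N$, and such that
\[\frac{p_1-N}{k_1}<r<\frac{p_1}{k_1}\quad\text{on }\Lint(M_1).\]
If $g_2>0$, then there is a class $\beta_2\in H_1(T)$ such that the integers $k_2=\beta_2\cdot u_2$ and $p_2=u_1\cdot\beta_2$ satisfy $k_2\geq g_2$ and $0<p_2<N$, and such that
\[\frac{p_2-N}{k_2}<\frac1r<\frac{p_2}{k_2}\quad\text{on }\Lint(M_2).\]
\end{lemma}

\begin{proof}
Take $\beta_1$ from Theorem \ref{thm:progression}, changing its sign if necessary so that $k_1\geq g_1$. Then $\Lint(M_1)$ avoids each of the slopes
\[r(\beta_1+ju_1)=\frac{p_1+jN}{k_1},\qquad j\in\Z.\]
It contains the slope $r=0$ by \eqref{eqn:longitudes}, so $N$ does not divide $p_1$. After adding a multiple of $u_1$ to $\beta_1$, we may assume that $0<p_1<N$. By Theorem \ref{thm:interval}, the set $\Lint(M_1)$ consists of the rational values of $r$ in an interval. This interval contains $0$ but neither $(p_1-N)/k_1$ nor $p_1/k_1$, which proves the first assertion. The second follows by exchanging $M_1$ and $M_2$ and reversing the orientation of $T$.
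\end{proof}

This already rules out one kind of gluing, recovering a result from \cite{bgh}.

\begin{corollary}\label{cor:distance}
If $d_1=1$ or $d_2=1$, then $|\lambda_1\cdot\lambda_2|\geq 2$.
\end{corollary}

\begin{proof}
Say $d_1=1$. Then $g_1>0$, since $F_1$ is not a disk. If $|\lambda_1\cdot\lambda_2|=1$, then $N=d_2$ divides $p_1=d_2(\beta_1\cdot\lambda_2)$, contrary to Lemma \ref{lem:trap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inequality}]
Suppose first that one of the genera vanishes, say $g_1=0$. Then $d_1\geq 2$, since $F_1$ is not a disk, and $d_2|\lambda_1\cdot\lambda_2|\geq 2$ by Corollary \ref{cor:distance}. Thus $N\geq 4$, which is the desired inequality.

Now suppose that both genera are positive. By Lemma \ref{lem:trap}, the slopes
\[r=\frac{p_1}{k_1}\quad\text{and}\quad r=\frac{p_1-N}{k_1}\]
do not belong to $\Lint(M_1)$. They must then belong to $\Lint(M_2)$, by Theorem \ref{thm:gluing}, and so the second half of the lemma gives
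\begin{equation}\label{eqn:strict}
p_1p_2>k_1k_2\quad\text{and}\quad(N-p_1)(N-p_2)>k_1k_2.
\end{equation}

We can improve these inequalities because $\beta_1$ and $\beta_2$ are integral classes. For any $v,v'\in H_1(T;\R)$ we have
\[N\,(v\cdot v')=(v\cdot u_2)(u_1\cdot v')-(u_1\cdot v)(v'\cdot u_2),\]
since both sides are alternating bilinear forms which agree on $(u_1,u_2)$. Applying this to $(\beta_1,\beta_2)$ shows that $N$ divides $p_1p_2-k_1k_2$. The two sides of each inequality in \eqref{eqn:strict} are therefore congruent mod $N$, whence
\[p_1p_2\geq k_1k_2+N\quad\text{and}\quad(N-p_1)(N-p_2)\geq k_1k_2+N.\]
Multiplying these together, we find that
\[(k_1k_2+N)^2\leq p_1(N-p_1)\cdot p_2(N-p_2)\leq\left(N^2/4\right)^2.\]
Thus $N^2-4N\geq 4k_1k_2\geq 4g_1g_2$.
\end{proof}

We now set up the proof of Theorem \ref{thm:main}. Let $L$ be a prime, oriented link in an integer homology sphere $W$, and let $T$ be an essential torus in its exterior. Then $T$ divides $W$ into two integer homology solid tori $V_1$ and $V_2$. For the next two lemmas, we assume that
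\begin{equation}\label{eqn:standing}
\text{both $V_1$ and $V_2$ meet $L$, and $\Sigma_n(L)$ is a rational homology sphere.}
\end{equation}
Let $\ell_i\subset T$ be an essential curve which bounds a connected, oriented surface $D_i\subset V_i$. Since $W$ is a homology sphere, we can arrange that $\ell_1$ and $\ell_2$ meet once. Let
\[w_i=D_i\cdot L\]
be the linking number of $\ell_i$ with $L$. Write $\pi:\Sigma_n(L)\to W$ for the covering map, and let $M_i=\pi^{-1}(V_i)$. This decomposition is also the starting point in \cite{bgh}.

\begin{lemma}\label{lem:pieces}
Every compressing disk for $T$ in $W$, transverse to $L$, meets $L$ at least twice. Moreover, $M_1$ and $M_2$ are knot manifolds, the preimage $\pi^{-1}(D_i)$ generates $H_2(M_i,\partial M_i)$, and we have
\[d_i=\gcd(w_i,n),\qquad\gcd(d_1,d_2)=1,\qquad N=n.\]
\end{lemma}

\begin{proof}
A compressing disk $E\subset V_1$ must meet $L$, because $T$ is essential. Suppose that it does so exactly once. Compressing $T$ along $E$ then gives a sphere which meets $L$ twice. The side of this sphere containing $V_2$ contains a whole component of $L$, so by primeness the other side is a ball with an unknotted arc. But then $V_1$ is a solid torus with core $L\cap V_1$, and $T$ is boundary-parallel, a contradiction. The same argument applies to $V_2$. It follows that $\pi^{-1}(T)$ is incompressible in the irreducible manifold $\Sigma_n(L)$.

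Each $M_i$ is connected, since $V_i$ contains a point of $L$ and such a point has only one preimage. If $\pi^{-1}(T)$ were disconnected, its components would thus be nonseparating, contrary to \eqref{eqn:standing}. So $\pi^{-1}(T)$ is a single torus, and the $M_i$ are knot manifolds. The cover of $T$ is determined by the homomorphism sending $\ell_i$ to $w_i\in\Z/n\Z$, and its connectedness says that $\gcd(w_1,w_2,n)=1$.

After a finger move, we may assume that $D_i$ meets $L$ transversely in at least one point. Then $\pi^{-1}(D_i)$ is connected, and its boundary consists of $\gcd(w_i,n)$ coherently oriented essential curves. A connected, oriented surface represents either zero or a primitive class, so $\pi^{-1}(D_i)$ is a rational Seifert surface for $M_i$. This gives the formula for $d_i$. Finally, $\pi^{-1}(\ell_1)$ and $\pi^{-1}(\ell_2)$ meet in $n$ points, all of the same sign, so $N=n$.
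\end{proof}

It remains to see that the genera grow as quickly as $N$ does. The next lemma is modeled on Edmonds' bound on the genus of a periodic knot \cite{edmonds}.

\begin{lemma}\label{lem:genus}
If $d_i\neq n$, then $2g(M_i)\geq n-2$.
\end{lemma}

\begin{proof}
We drop the subscript $i$. Let $c=[\pi^{-1}(D)]$, a generator of $H_2(M,\partial M)$ which is fixed by the deck group. We first find a connected, oriented surface $R\subset V$, transverse to $L$ and homologous to $D$, whose preimage minimizes the Thurston norm.

Triangulate $V$ with $L\cap V$ in the 1-skeleton, and lift this triangulation to $M$. The $n$ translates of a least weight taut representative of $c$ are again such representatives. By Theorem \ref{thm:normal}, their Haken sum $P$ represents $nc$ and has $\chi_-(P)=n\,x(M)$. Its normal coordinates are invariant under the deck group, so after a normal isotopy it is the preimage of a normal surface in $V$.

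Each component of $P$ represents $0$ or $\pm c$, so at least $n$ of them represent $c$, and each of these must have $\chi_-$ equal to $x(M)$. Let $P_0$ be one of them, and let $R=\pi(P_0)$. A deck transformation which preserves $P_0$ fixes the class $c\neq 0$, and hence preserves the orientation of $P_0$. Thus $R$ is a connected, oriented surface transverse to $L$. If $P_0$ has $k$ distinct translates, then $\pi^{-1}(R)$ represents $kc$, which means that $[R]=k[D]$. Since $R$ is connected, $k=1$. So $\pi^{-1}(R)=P_0$, as desired.

Let $m=|R\cap L|$. The hypothesis $d\neq n$ implies that $w\neq 0$, and therefore
\[m\geq|w|\geq d\geq 1.\]
The Riemann--Hurwitz formula gives $x(M)\geq-\chi(P_0)=(n-1)m-n\chi(R)$. Combining this with \eqref{eqn:norm}, we obtain
\[2g(M)=x(M)+2-d\geq(n-2)m+2-n\chi(R).\]
If $R$ is not a disk, then $\chi(R)\leq 0$ and the right side is at least $n$. If $R$ is a disk, then $m\geq 2$ by Lemma \ref{lem:pieces}, and the right side equals $(n-2)(m-1)\geq n-2$.
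\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T$ be an essential torus in the exterior of $L$. If one side of $T$ is disjoint from $L$, then that side is a knot manifold and Theorem \ref{thm:satellite} applies. Otherwise, suppose for a contradiction that $\Sigma_n(L)$ is an $L$-space, so that \eqref{eqn:standing} holds.

If $d_1=n$, then Lemma \ref{lem:pieces} gives $d_2=1$ and
\[|\lambda_1\cdot\lambda_2|=\frac{N}{d_1d_2}=1,\]
contradicting Corollary \ref{cor:distance}. Likewise, $d_2\neq n$. We may therefore apply Lemma \ref{lem:genus} to both sides. Since $N=n$, Theorem \ref{thm:inequality} now says that
\[n(n-4)\geq 4\,g(M_1)\,g(M_2)\geq(n-2)^2=n(n-4)+4,\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ade}]
The exterior of $L$ is irreducible, and it contains no essential torus by Theorem \ref{thm:main}. By Thurston's hyperbolization theorem, it is either hyperbolic or Seifert fibered. In the second case, it is shown in \cite{bgh-seifert} that no cyclic branched cover of $L$ is an $L$-space unless $L$ is an ADE link up to mirroring and orientation.
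\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
The manifold $\Sigma_n(L)$ is a Dehn filling of a finite cover of a graph manifold. It is irreducible, so it is itself a graph manifold. If it has positive first Betti number, then it has a coorientable taut foliation by \cite{gabai} and a left-orderable fundamental group by \cite{brw}. Otherwise both properties follow from Theorem \ref{thm:main}, because the $L$-space conjecture holds for graph manifolds \cite{bc,hrrw}.
\end{proof}

\section{The extremal summand of a knot manifold}\label{sec:extremal}

In this section we prove Theorem \ref{thm:progression}. There is nothing to prove if $\Lint(M)$ is empty, so we assume throughout that it is not. We keep the notation of \S\ref{sec:background}, abbreviate $g=g(M)$ and $x=x(M)$, and represent each slope in $\Lint(M)$ by the primitive class $\alpha$ with $\alpha\cdot u>0$.

The first lemma, which is contained in \cite{rr}, expresses the persistence of the extremal summand. The knot Floer homology groups for all slopes in $\Lint(M)$ are read off from one subset of $H$, whose lowest level supports the extremal summand of each of them.

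\begin{lemma}\label{lem:support}
There is a subset $S\subset H$ with $\min\phi(S)=0$, containing every $h$ with $\phi(h)$ sufficiently large, such that
\[\tau(M)\doteq\sum_{h\in S}[h].\]
For every $\alpha\in\Lint(M)$, we have $S+\iota\alpha\subset S$. Moreover, $\hfkhat(M(\alpha),K_\alpha)$ has one generator at each element of $B_\alpha=S\setminus(S+\iota\alpha)$, and no others.
\end{lemma}

\begin{proof}
Let $\alpha\in\Lint(M)$. By Theorem \ref{thm:interval} and Proposition \ref{prop:hfk}(1), the group $\hfkhat(M(\alpha),K_\alpha)$ has exactly one generator in each coset of $\langle\iota\alpha\rangle$, and these generators all have the same sign in the Euler characteristic. Let $B\subset H$ be its support. Dividing by $1-[\iota\alpha]$ in $\Lambda$ gives
\[\tau(M)\doteq\sum_{b\in B}\sum_{j\geq 0}[b+j\,\iota\alpha].\]
The terms on the right are distinct. They form a set $S$ which contains every element with $\phi$ sufficiently large, is closed under adding $\iota\alpha$, and satisfies $S\setminus(S+\iota\alpha)=B$. This set is determined up to translation by $\tau(M)$, and so up to translation it does not depend on $\alpha$. We fix a translate with $\min\phi(S)=0$.
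\end{proof}

To rule out a slope, it is thus enough to find an element of $S$ and a higher element outside of $S$ whose difference comes from $\partial M$. The extremal summand provides an element of $S$ which is very low. The difficulty is that the second element must lie in the same coset of $\im\iota$ as the first, and there are $|\Tors H|$ cosets. The next lemma overcomes this by showing that $S$ has the same size, in a regularized sense, in all of them. Compare \cite[\S7]{rr}, where a count of this kind is used to characterize the case $g=0$.

\begin{lemma}\label{lem:balance}
For every coset $s\in Q=H/\im\iota$, we have
\[\sum_{h\in S\cap s}t^{\phi(h)}=\frac{1}{1-t}-\frac{x+1}{2}+O(1-t)\qquad\text{as }t\to 1^-.\]
\end{lemma}

\begin{proof}
For each character $\rho:Q\to U(1)$, viewed as a character of $H$, let
\[\tau_\rho(t)=\sum_{h\in S}\rho(h)\,t^{\phi(h)}.\]
This series converges for $|t|<1$, and by orthogonality of characters,
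\begin{equation}\label{eqn:fourier}
\sum_{h\in S\cap s}t^{\phi(h)}=\frac{1}{|Q|}\sum_\rho\overline{\rho(s)}\,\tau_\rho(t).
\end{equation}

Suppose first that $\rho$ is nontrivial. We claim that the twisted homology $H_*(M;\C_\rho)$ is nonzero. If it vanished, then so would $H^*(M;\C_\rho)$, since $\rho$ is unitary, and hence so would $H_*(M,\partial M;\C_\rho)$ by Poincar\'e duality. It would follow that $H_*(\partial M;\C_\rho)=0$. But $\rho$ is trivial on $\partial M$, so this last group is the ordinary homology of a torus, which proves the claim.

In the notation of \eqref{eqn:fox}, choose an edge with $\rho(e_j)\neq 1$. Then the twisted boundary map from edges to the vertex is surjective. If $\rho(\det A_j)$ were nonzero, then the boundary map from faces to edges would be injective. The twisted chain complex has Euler characteristic zero, so it would be acyclic, contrary to the claim. Thus $\rho(\det A_j)=0$. Applying the ring homomorphism $[h]\mapsto\rho(h)t^{\phi(h)}$ to \eqref{eqn:fox}, we conclude that
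\[\big(1-\rho(e_j)t^{\phi(e_j)}\big)\,\tau_\rho(t)\]
is a Laurent polynomial which vanishes at $t=1$. The first factor does not vanish there, so
\begin{equation}\label{eqn:nontrivial}
\tau_\rho(t)=O(1-t).
\end{equation}

For the trivial character, choose any $\alpha\in\Lint(M)$ and let $a=\alpha\cdot u$. Then
\[\tau_1(t)=\frac{1}{1-t^a}\sum_{b\in B_\alpha}t^{\phi(b)}.\]
The set $B_\alpha$ has $|H/\langle\iota\alpha\rangle|=a\,|Q|$ elements, and the least value of $\phi$ on it is $0$. By Proposition \ref{prop:hfk}(2), the mean value of $\phi$ on it is therefore $(x+a)/2$. Write $\epsilon=1-t$, so that $t^k=1-k\epsilon+O(\epsilon^2)$ and
\begin{equation}\label{eqn:expansion}
\frac{a}{1-t^a}=\frac1\epsilon+\frac{a-1}{2}+O(\epsilon).
\end{equation}
We find that
\[\frac{\tau_1(t)}{|Q|}=\left(\frac1\epsilon+\frac{a-1}{2}+O(\epsilon)\right)\left(1-\frac{x+a}{2}\,\epsilon+O(\epsilon^2)\right)=\frac1\epsilon-\frac{x+1}{2}+O(\epsilon).\]
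Substituting this and \eqref{eqn:nontrivial} into \eqref{eqn:fourier} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:progression}]
Let $y\in S$ support a generator of the extremal summand, so that $\phi(y)=0$, and let $s=y+\im\iota$. The values of $\phi$ on $s$ are the multiples of $d$, and each is taken exactly $d$ times. Let
\[G=\{h\in s\mid\phi(h)\geq 0\text{ and }h\notin S\}.\]
This set is finite by Lemma \ref{lem:support}, and
\[\sum_{h\in G}t^{\phi(h)}=\frac{d}{1-t^d}-\sum_{h\in S\cap s}t^{\phi(h)}.\]
Let $t\to 1^-$. Using Lemma \ref{lem:balance}, the expansion \eqref{eqn:expansion} with $d$ in place of $a$, and \eqref{eqn:norm}, we obtain
\[|G|=\frac{d-1}{2}+\frac{x+1}{2}=g+d-1.\]

In particular, $G$ is nonempty. Let $z\in G$ maximize $\phi$, and set $k=\phi(z)$. There are exactly $k+d$ elements of $s$ with $0\leq\phi\leq k$. They include all of $G$ as well as $y\notin G$, so
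\[k+d\geq|G|+1=g+d.\]
Since $y$ and $z$ lie in the same coset, we can write $z-y=\iota\beta$ for some $\beta\in H_1(\partial M)$, and then $\beta\cdot u=k\geq g$.

Finally, suppose that $\beta+ju$ has slope $\alpha\in\Lint(M)$ for some integer $j$. Both $\beta+ju$ and $\alpha$ pair positively with $u$, so $\beta+ju=m\alpha$ for a positive integer $m$. Since $\iota u=0$, Lemma \ref{lem:support} tells us that
\[z=y+\iota(\beta+ju)=y+m\,\iota\alpha\in S.\]
This contradicts the fact that $z\in G$.
\end{proof}

\begin{remark}
When $H\cong\Z$ there is only one coset, and Proposition \ref{prop:hfk}(2) shows directly that the largest element of $G$ is at level $x=2g-1$. The last paragraph of the proof then recovers the theorem of Boyer, Gordon, and Hu that no slope whose distance from $\lambda$ divides $2g-1$ lies in $\Lint(M)$ \cite{bgh}. Lemma \ref{lem:balance} shows that allowing arbitrary torsion costs less than a factor of two.
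\end{remark}

\begin{thebibliography}{HRRW20}

\bibitem[BS22]{bs}
J.~A. Baldwin and S.~Sivek, \emph{Instanton L-spaces and splicing}, Ann. H. Lebesgue \textbf{5} (2022), 1213--1233.

\bibitem[BMP03]{bmp}
M.~Boileau, S.~Maillot, and J.~Porti, \emph{Three-dimensional orbifolds and their geometric structures}, Panoramas et Synth\`eses, vol.~15, Soc. Math. France, 2003.

\bibitem[BC17]{bc}
S.~Boyer and A.~Clay, \emph{Foliations, orders, representations, L-spaces and graph manifolds}, Adv. Math. \textbf{310} (2017), 159--234.

\bibitem[BGH21]{bgh}
S.~Boyer, C.~McA. Gordon, and Y.~Hu, \emph{Slope detection and toroidal 3-manifolds}, arXiv:2106.14378.

\bibitem[BGH25]{bgh-seifert}
S.~Boyer, C.~McA. Gordon, and Y.~Hu, \emph{Cyclic branched covers of Seifert links and properties related to the ADE link conjecture}, J. Lond. Math. Soc. (2025).

\bibitem[BGW13]{bgw}
S.~Boyer, C.~McA. Gordon, and L.~Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. \textbf{356} (2013), 1213--1245.

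\bibitem[BRW05]{brw}
S.~Boyer, D.~Rolfsen, and B.~Wiest, \emph{Orderable 3-manifold groups}, Ann. Inst. Fourier \textbf{55} (2005), 243--288.

\bibitem[Edm84]{edmonds}
A.~L. Edmonds, \emph{Least area Seifert surfaces and periodic knots}, Topology Appl. \textbf{18} (1984), 109--113.

\bibitem[Eft18]{eftekhary}
E.~Eftekhary, \emph{Bordered Floer homology and existence of incompressible tori in homology spheres}, Compos. Math. \textbf{154} (2018), 1222--1268.

\bibitem[FJR11]{fjr}
S.~Friedl, A.~Juh\'asz, and J.~Rasmussen, \emph{The decategorification of sutured Floer homology}, J. Topol. \textbf{4} (2011), 431--478.

\bibitem[Gab83]{gabai}
D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. \textbf{18} (1983), 445--503.

\bibitem[GL14]{gl}
C.~McA. Gordon and T.~Lidman, \emph{Taut foliations, left-orderability, and cyclic branched covers}, Acta Math. Vietnam. \textbf{39} (2014), 599--635; corrigendum, \textbf{42} (2017), 775--776.

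\bibitem[HRRW20]{hrrw}
J.~Hanselman, J.~Rasmussen, S.~D. Rasmussen, and L.~Watson, \emph{L-spaces, taut foliations, and graph manifolds}, Compos. Math. \textbf{156} (2020), 604--612.

\bibitem[HRW24]{hrw}
J.~Hanselman, J.~Rasmussen, and L.~Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. \textbf{37} (2024), 391--498.

\bibitem[HL16]{hl}
M.~Hedden and A.~S. Levine, \emph{Splicing knot complements and bordered Floer homology}, J. Reine Angew. Math. \textbf{720} (2016), 129--154.

\bibitem[Juh15]{juhasz}
A.~Juh\'asz, \emph{A survey of Heegaard Floer homology}, New ideas in low dimensional topology, World Scientific, 2015, pp.~237--296.

\bibitem[Ni09]{ni}
Y.~Ni, \emph{Link Floer homology detects the Thurston norm}, Geom. Topol. \textbf{13} (2009), 2991--3019.

\bibitem[OS04]{os-genus}
P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. \textbf{8} (2004), 311--334.

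\bibitem[RR17]{rr}
J.~Rasmussen and S.~D. Rasmussen, \emph{Floer simple manifolds and L-space intervals}, Adv. Math. \textbf{322} (2017), 738--805.

\bibitem[TW96]{tw}
J.~L. Tollefson and N.~Wang, \emph{Taut normal surfaces}, Topology \textbf{35} (1996), 55--75.

\bibitem[Tur02]{turaev}
V.~Turaev, \emph{Torsions of 3-dimensional manifolds}, Progress in Mathematics, vol.~208, Birkh\"auser, 2002.

\end{thebibliography}

\end{document}
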